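\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\hil}{\mathcal H}
\newcommand{\mfh}{\mathfrak h}
\newcommand{\mfa}{\mathfrak A}
\newcommand{\mcR}{\mathcal R}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcU}{\mathcal U}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcT}{\mathcal T}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\bnd}{\mathrm{bnd}}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
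\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Gapped quantum spin systems at arbitrary coupling:\\ Asymptotic completeness outside the three-particle spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two-particle asymptotic completeness for translation invariant quantum spin systems on $\Z^d$, in any dimension, whose ground state lies in the trivial gapped phase and satisfies a stability condition. Outside the three-particle spectrum, and in particular below three times the gap, every state orthogonal to the ground state is a superposition of bound states and two-particle Haag--Ruelle scattering states. We need no small parameter and no conserved particle number. The existence of mass shells is part of the conclusion, and they may cross or be flat. We verify our assumptions for the transverse field Ising model in its entire paramagnetic phase.
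\end{abstract}

\tableofcontents

\section{Introduction}

Scattering theory for quantum spin systems has by now a model-independent foundation. Haegeman et al.\ \cite{HMNOSV} showed that states on an isolated mass shell are created by almost local operators. Bachmann, Dybalski and Naaijkens \cite{BDN} constructed the Haag--Ruelle scattering states of such particles from the Lieb--Robinson bound. Much less is known about asymptotic completeness (AC), that is, whether these states together with the bound states exhaust the Hilbert space.

Graf and Schenker \cite{GS} proved AC for two magnons in the Heisenberg ferromagnet, where the number of magnons is conserved. For weak perturbations of non-interacting systems, particles and scattering states were constructed by Yarotsky \cite{Ya}. For Euclidean lattice theories, Auil and Barata \cite{AB} derived two-particle AC from hypotheses on the Bethe--Salpeter kernel, by the method of \cite{SZ}. For general gapped spin systems one has the convergence of particle detectors, given a suitable mass shell \cite{Dy,Kr}. This does not exclude states which the detectors miss, and two-particle AC remained open, cf.\ \cite[Section 5.3]{Kr}. In the present paper we prove it, in every dimension and without perturbation theory, for all stable ground states in the trivial phase. This class contains the transverse field Ising model for all fields above the critical one.

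We make two assumptions. The first is that a locality preserving automorphism turns the ground state $\Omega$ into a product state. The Hilbert space then has a basis labelled by finite configurations of excited sites, and we let $N$ count these sites. The Hamiltonian $H$ does not conserve $N$, and a particle is in general a superposition of configurations of all sizes. The second assumption is that $\Omega$ remains a ground state of $H-cN$ for some $c>0$. Nothing else is assumed about the spectrum. Writing $\Sigma$ for the energy-momentum spectrum on $\Omega^\perp$, we show that $\Sigma$ consists of analytic mass shells outside $\Sigma+\Sigma$, and that AC holds outside $\Sigma+\Sigma+\Sigma$.

Let us outline the proof. The main task is to show that a state which spreads out consists of two particles. We cut a configuration at the first gap longer than $R$ in a given coordinate direction. This defines a partial isometry $S_R$ from $\Omega^\perp$ to $\Omega^\perp\otimes\Omega^\perp$, and we compare $H$ with the extended Hamiltonian $H^\ex=H\otimes1+1\otimes H$. As the cut is sharp, $S_RH-H^\ex S_R$ need not be small for any particular $R$. However, a local term of $H$ can affect the cut of a given configuration only for a few values of $R$. This yields
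\begin{equation}\label{intro}
\sum_{R\ge1}\bigl\|(H^\ex)^{-1/2}(S_RH-H^\ex S_R)\psi\bigr\|^2\le C\|H^{1/2}\psi\|^2 .
\end{equation}
Thus every state of bounded energy can be cut at some large scale with almost no change of energy. Outside $\Sigma+\Sigma+\Sigma$ both pieces must then lie on isolated mass shells. Estimate \eqref{intro} gives both the existence of the mass shells and the reduction to a two-body problem.

Several of our tools come from non-relativistic quantum field theory. The comparison with an extended Hamiltonian is due to Derezi\'nski and G\'erard \cite{DG}. Our conjugate operator is built from a vector field adapted to the unknown dispersion relations, as in \cite{GN,MR}. As in the work of Dybalski and M{\o}ller \cite{DM}, we sort states by this operator rather than by their velocities, which makes level crossings harmless. The final step is the argument of Enss \cite{En} in the form given by Mourre \cite{Mo}. For the Ising model the stability condition is the delicate point. We derive it from the sharpness of the phase transition \cite{BG}, the correlation inequality of Ding, Song and Sun \cite{DSS}, and the spectral independence theorem of \cite{ALO}.

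We do not treat the three-particle spectrum. Neither do we treat topologically ordered ground states, for which the two pieces of a configuration may carry charges.

The paper is arranged as follows. Section~\ref{prelim} contains the assumptions and results. In Section~\ref{splitting} we prove \eqref{intro}, and in Section~\ref{isolated} we construct the mass shells. Section~\ref{propagation} provides a propagation estimate for $H^\ex$, from which we obtain AC in Section~\ref{AC}. The Ising model is the subject of Section~\ref{ising}. Two technical arguments are given in the appendices.

\section{Preliminaries and Results}\label{prelim}

\subsection{Hamiltonian}

We place a copy of $\C^{q+1}$ at each site of $\Z^d$, $d\geq 1$. Let $\mfa$ be the quasi-local algebra, $\mfa(\Lambda)$ the algebra of a finite set $\Lambda$, and $\tau_y$ the translations. Distances refer to the maximum norm, $\Lambda_r(y)$ is the cube of radius $r$ around $y$, and $\Lambda_r:=\Lambda_r(0)$. An operator $A\in\mfa$ is \emph{almost local} if $\dist(A,\mfa(\Lambda_r))=O(r^{-\infty})$. These operators form a Fr\'echet space $\mfa_\infty$, with seminorms $\|A\|+\sup_r r^n\dist(A,\mfa(\Lambda_r))$, in which the local operators are dense.

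The dynamics $\beta_t$ is generated by $\sum_y\tau_y(h)$, where $h=h^*$ and $\dist(h,\mfa(\Lambda_r))$ decays exponentially. The Lieb--Robinson bound gives $v_0,\kappa>0$ such that, for local $A,A'$,
\begin{equation}\label{LR}
\|[\tau_y(A),\beta_t(A')]\|\le C_{A,A'}\,\e^{v_0|t|-\kappa|y|}.
\end{equation}
It also implies that for $A\in\mfa_\infty$ each seminorm of $\beta_t\tau_y(A)$ is polynomially bounded in $(t,y)$. Hence smearing with Schwartz functions preserves $\mfa_\infty$, see \cite[Sections 2 and 3]{BDN}.

Let $\omega$ be a translation invariant ground state and $(\hil,\Omega)$ its GNS representation. We denote the Hamiltonian by $H\ge0$ and the translations by $U(y)=\e^{-\ii P\cdot y}$, where $P$ takes values in $\T^d$. We have
\begin{equation}\label{generator}
HA\Omega=\sum_y[\tau_y(h),A]\Omega,\qquad A\in\mfa_\infty .
\end{equation}
The space $\mfa_\infty\Omega$ is invariant under $\e^{\ii tH}$, and \eqref{generator} is continuous in $A$. Thus every dense subspace of $\mfa_\infty$, applied to $\Omega$, gives a core for $H$.

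\begin{condition}[\textbf{Trivial phase}]\label{C1}
There are a unit vector $e_0\in\C^{q+1}$ and an automorphism $\alpha$ of $\mfa$, commuting with translations, such that $\alpha(\mfa_\infty)=\mfa_\infty$ and $\omega\circ\alpha$ is the product state defined by $e_0$.
\end{condition}

Such automorphisms are provided by the spectral flow along a gapped path of Hamiltonians \cite{BMNS}. By the closed graph theorem $\alpha^{\pm1}$ are continuous on $\mfa_\infty$.

We complete $e_0$ to an orthonormal basis $e_0,\dots,e_q$. A \emph{configuration} is a finitely supported map $Z\colon\Z^d\to\{0,\dots,q\}$. Distances, diameters and intersections of configurations refer to their supports. By Condition~\ref{C1}, $\hil$ has an orthonormal basis $|Z\ran$ on which $\alpha(A)$ acts as $A$ acts on $\bigotimes_ye_{Z(y)}$. The empty configuration is $\Omega$. We let $N$ and $D$ be the operators of multiplication by the number of sites of $Z$ and by $\diam Z$. Thus $N=\sum_y\alpha(n_y)$, where $n_y=1-|e_0\ran\lan e_0|$ acts at $y$.

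\begin{condition}[\textbf{Stability}]\label{C2}
There is $c>0$ such that $H\ge cN$ in the sense of forms.
\end{condition}

\begin{remark}
Condition~\ref{C2} implies a spectral gap. If $\omega$ is itself a product state, the condition can be enforced by an arbitrarily weak field $\epsilon\sum_yn_y$, however strong the interaction is. A gap alone does not suffice for our results. In the ordered phase of the Ising chain the excitation spectrum begins with a continuum of pairs of domain walls and there is no mass shell \cite{Pf}. Decoupled chains give such examples in every dimension.
\end{remark}

Conditions~\ref{C1} and~\ref{C2} are assumed everywhere except in Section~\ref{ising}. The letter $B$ always denotes a cube $\Lambda_r(y)$, and $r$ its radius. We write $Q_B$ for the projection onto the configurations which meet $B$. The following lemma is proved in Appendix~\ref{local-form}.

\begin{lemma}\label{local}
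There is a translation covariant family of self-adjoint operators $h_B\in\alpha(\mfa(B))$, with $h_B=Q_Bh_BQ_B$ and $\|h_B\|=O(r^{-\infty})$, such that $H=\sum_Bh_B$ in the sense of forms. The operators $H$ and $N$ have the same form domain.
\end{lemma}

Since $\sum_yQ_{\Lambda_r(y)}\le|\Lambda_r|N$, we have for every $n$
\begin{equation}\label{QN}
\sum_B(1+r)^n\|h_B\|\,Q_B\le C_nN .
\end{equation}

\subsection{Extended Hamiltonian}

From now on we restrict $H$ to $\hil':=\Omega^\perp$. The extended space $\hil^\ex:=\hil'\otimes\hil'$ has the basis $|X,Y\ran$ of pairs of non-empty configurations. We put
\[
H^\ex:=H\otimes1+1\otimes H
\]
and define $P^\ex$, $N^\ex$ and $h_B^\ex$ likewise. The projection $Q_B^\ex$ onto pairs such that $X$ or $Y$ meets $B$ satisfies \eqref{QN} with $N^\ex$ in place of $N$. Let $m(Z)\in\Z^d$ be the coordinatewise minimum of the sites of $Z$. We introduce the multiplication operators
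\[
x:=m(X)-m(Y),\qquad D^\ex:=1+\diam X+\diam Y .
\]

A pair is \emph{separated} if $\dist(X,Y)>\max(\diam X,\diam Y)$. A separated pair is determined, up to order, by its union. Indeed, let $X\cup Y=X'\cup Y'$ with $\dist(X',Y')\le\dist(X,Y)$. Then $X'$ and $Y'$ have diameters smaller than $\dist(X,Y)$, so each lies inside $X$ or inside $Y$. We define the identification operator $J\colon\hil^\ex\to\hil'$ by
\[
J|X,Y\ran:=2^{-1/2}|X\cup Y\ran
\]
for separated pairs, and by zero otherwise. If $P_{\rm s}$ projects onto symmetric tensors and $\one_{\rm sep}$ onto separated pairs, then
\begin{equation}\label{JJ}
J^*J=P_{\rm s}\one_{\rm sep}.
\end{equation}

Translations act freely on non-empty configurations and on pairs. Hence $\hil'$ and $\hil^\ex$ are direct integrals over the total momentum $K\in\T^d$. The fiber at $K$ consists of the functions which are multiplied by $\e^{\ii K\cdot y}$ when their argument is shifted by $y$, and which are square summable over the orbits. We identify the fibers of $\hil'$ with $\mfh:=\ell^2(\{Z: m(Z)=0\})$, and denote the fiber Hamiltonians by $H(k)$. In Appendix~\ref{local-form} we show:

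\begin{lemma}\label{smooth}
The operators $N^{-1/2}H(k)N^{-1/2}$ are bounded, are bounded below by $c$, and depend smoothly on $k$ in norm. In particular $H(k)^{-1}$ is smooth in norm.
\end{lemma}

Fixing $m(Y)=0$ and taking the Fourier transform in $x$, we identify the fibers of $\hil^\ex$ with $L^2(\T^d;\mfh\otimes\mfh)$. Then $x=\ii\nabla_k$, and $H^\ex(K)$ is multiplication by
\begin{equation}\label{M}
M(k):=H(k)\otimes1+1\otimes H(K-k).
\end{equation}

\begin{remark}\label{fibers}
We will prove some inequalities between translation invariant forms on the full spaces. They then hold in almost every fiber. By Lemma~\ref{smooth} the forms involved are continuous in $K$ on finitely supported vectors, so the inequalities hold in every fiber.
\end{remark}

\subsection{Results}

The energy-momentum spectrum on $\hil'$ is the closed set $\Sigma:=\{(k,E):E\in\sigma(H(k))\}$. We put
\[
\Sigma_2:=\Sigma+\Sigma,\qquad \Sigma_3:=\Sigma+\Sigma_2,\qquad \Sigma_1:=\Sigma\setminus\Sigma_2,\qquad \mcR:=(\T^d\times\R)\setminus\Sigma_3,
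\]
and $\mcR(K):=\{E:(K,E)\in\mcR\}$. The sets $\Sigma_2$ and $\Sigma_3$ are closed. If $\gamma$ is the spectral gap, then $\Sigma_1$ contains all points of $\Sigma$ below $2\gamma$, and $\mcR$ contains all energies below $3\gamma$. We note that
\begin{equation}\label{kinematics}
p,p'\in\Sigma\ \text{ and }\ p+p'\in\mcR\quad\Longrightarrow\quad p,p'\in\Sigma_1 .
\end{equation}
Our first result justifies calling $\hil_1:=\one_{\Sigma_1}(P,H)\hil'$ the one-particle space.

\begin{theorem}\label{particles}
Assume Conditions~\ref{C1} and~\ref{C2}, and let $(k_0,E_0)\in\Sigma_1$. Then $E_0$ is an isolated eigenvalue of $H(k_0)$ of finite multiplicity. Near $(k_0,E_0)$ the set $\Sigma$ consists of the eigenvalues of a Hermitian matrix which is real analytic in $k$.
\end{theorem}

The space of bound states $\hil_\bnd\subset\hil'$ is the direct integral of the pure point subspaces of $H(K)$. It contains $\hil_1$ and the states on embedded mass shells. The space of asymptotic two-particle states $\hil_2$ consists of the symmetric vectors in $\one_{\mcR}(P^\ex,H^\ex)\hil^\ex$ whose fibers lie in the continuous subspaces of $H^\ex(K)$. By \eqref{kinematics} it is a subspace of $\hil_1\otimes\hil_1$. The restriction to continuous subspaces removes only pairs of mass shells with identically vanishing relative velocity, cf.\ the proof of Corollary~\ref{HR}.

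\begin{theorem}\label{main}
Assume Conditions~\ref{C1} and~\ref{C2}.
\begin{enumerate}
\item[(a)] The wave operators
\[
W^\pm:=\operatorname*{s-lim}_{t\to\pm\infty}\e^{\ii tH}J\e^{-\ii tH^\ex}
\]
exist on $\hil_2$. They are isometric and intertwine $(P^\ex,H^\ex)$ with $(P,H)$.
\item[(b)] Asymptotic completeness holds in $\mcR$:
\[
\one_{\mcR}(P,H)\hil'=\one_{\mcR}(P,H)\hil_\bnd\oplus\Ran W^\pm .
\]
In particular the scattering operator $(W^+)^*W^-$ is unitary on $\hil_2$.
\item[(c)] For every $K$, the operator $H(K)$ has no singular continuous spectrum in $\mcR(K)$. There is a countable, relatively closed set $\mcT(K)\subset\mcR(K)$ such that each compact subset of $\mcR(K)\setminus\mcT(K)$ contains finitely many eigenvalues of $H(K)$, counted with multiplicity.
\end{enumerate}
\end{theorem}

The operator $J$ depends on $\alpha$, but the wave operators do not, because they agree with those of Haag--Ruelle theory \cite{BDN}. Let $A\in\mfa_\infty$ satisfy $A\Omega\in\hil_1$ and $HA\Omega=\varepsilon(P)A\Omega$ for a smooth real function $\varepsilon$. For $f\in C^\infty(\T^d)$ the corresponding Haag--Ruelle operator is
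\[
A_t:=\sum_yf_t(y)\,\beta_t\tau_y(A),\qquad f_t(y):=\int_{\T^d}\frac{dk}{(2\pi)^d}\,\e^{\ii k\cdot y-\ii t\varepsilon(k)}f(k).
\]
The vector $\xi:=A_t\Omega=f(P)A\Omega$ does not depend on $t$. The set $\nabla\varepsilon(\supp f)$ is called the velocity support.

\begin{corollary}\label{HR}
Let $A_t,A_t'$ be Haag--Ruelle operators with disjoint velocity supports, such that $\xi\otimes\xi'\in\one_{\mcR}(P^\ex,H^\ex)\hil^\ex$. Then
\[
\lim_{t\to\pm\infty}A_tA_t'\Omega=\sqrt2\,W^\pm P_{\rm s}(\xi\otimes\xi').
\]
For either sign, these vectors and $\one_{\mcR}(P,H)\hil_\bnd$ span a dense subspace of $\one_{\mcR}(P,H)\hil'$.
\end{corollary}

Finally, consider the transverse field Ising model on cubes $\Lambda$ with free boundary conditions,
\[
H_\Lambda=-\lambda\sum_{\lan y,z\ran\subset\Lambda}\sigma^{(3)}_y\sigma^{(3)}_z-\sum_{y\in\Lambda}\sigma^{(1)}_y ,
\]
where the first sum runs over nearest neighbours. Let $\lambda_c$ be the critical coupling, above which the ground state has a spontaneous magnetization.

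\begin{theorem}\label{ising-thm}
For every $d\ge1$ and $0\le\lambda<\lambda_c$, the infinite volume limit of the ground states of $H_\Lambda$ satisfies Conditions~\ref{C1} and~\ref{C2}. Hence Theorems~\ref{particles} and~\ref{main} and Corollary~\ref{HR} hold in the whole paramagnetic phase.
\end{theorem}

\section{Splitting estimates}\label{splitting}

Fix a direction $i\in\{1,\dots,d\}$ and an integer $R\ge1$. List the distinct $i$-th coordinates of the sites of $Z$ in increasing order, and call the differences of consecutive entries \emph{gaps}. If some gap exceeds $R$, we cut $Z$ at the first such gap into a lower part $X$ and an upper part $Y$, and set
\[
S^i_R|Z\ran:=|X,Y\ran .
\]
Otherwise we set $S_R^i|Z\ran:=0$. This is a translation invariant partial isometry with $N^\ex S^i_R=S^i_RN$. We often omit the index $i$.

\begin{proposition}\label{split}
The forms $T_R:=S_RH-H^\ex S_R$ satisfy
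\[
\sum_{R\ge1}\bigl\|(N^\ex)^{-1/2}T_R\psi\bigr\|^2\le C\|N^{1/2}\psi\|^2 .
\]
The same bound holds in every fiber.
\end{proposition}

\begin{proof}
By Lemma~\ref{local}, $T_R=\sum_BT_{R,B}$, where $T_{R,B}:=S_Rh_B-h_B^\ex S_R$. We have $\|T_{R,B}\|\le3\|h_B\|$ and $T_{R,B}=Q_B^\ex T_{R,B}Q_B$.

Let $Z$ meet $B$, and let $[s,s+2r]$ be the projection of $B$ on the $i$-th axis. Let $s_-$ be the largest $i$-th coordinate of $Z$ below $s$, and $s_+$ the smallest one above $s+2r$. We set $s_\pm=\pm\infty$ if there is none. Call $R$ \emph{critical} for $(Z,B)$ if it belongs to
\[
[0,2r]\ \cup\ [s-s_-,\,s-s_-+2r]\ \cup\ [s_+-s-2r,\,s_+-s].
\]
There are at most $6r+3$ critical values.

The vector $h_B|Z\ran$ is a combination of configurations $Z'$ which meet $B$ and agree with $Z$ outside $B$. For each such $Z'$, the gaps inside $[s,s+2r]$, the gap starting at $s_-$ and the gap ending at $s_+$ lie in the three intervals above, respectively. All other gaps are those of $Z$. Suppose that $R$ is not critical. Then either none of the $Z'$ is cut, or all of them are cut at the same place as $Z$, with $B$ on one side of the cut. In the second case $h_B$ acts on the part which meets $B$ and annihilates the other part. In both cases $T_{R,B}|Z\ran=0$.

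Let $C_{R,B}$ project onto the configurations $Z$ which meet $B$ and for which $R$ is critical. We have shown that
\[
T_{R,B}=Q_B^\ex T_{R,B}C_{R,B},\qquad \sum_RC_{R,B}\le(6r+3)Q_B .
\]
For any finite family of vectors $\phi_R$, the Cauchy--Schwarz inequality and \eqref{QN} give
\begin{align*}
\Bigl|\sum_R\lan\phi_R,T_R\psi\ran\Bigr|
&\le3\Bigl(\sum_{R,B}\|h_B\|\,\|Q_B^\ex\phi_R\|^2\Bigr)^{1/2}\Bigl(\sum_{R,B}\|h_B\|\,\|C_{R,B}\psi\|^2\Bigr)^{1/2}\\
&\le C\Bigl(\sum_R\|(N^\ex)^{1/2}\phi_R\|^2\Bigr)^{1/2}\|N^{1/2}\psi\| .
\end{align*}
The claim follows by duality and Remark~\ref{fibers}.
\end{proof}

In the rest of this section we fix $K$, $E_0$ and $\delta>0$, and write
\begin{equation}\label{intervals}
I:=[E_0-\delta,E_0+\delta],\qquad I':=[E_0-2\delta,E_0+2\delta].
\end{equation}

\begin{corollary}\label{sylvester}
For $\psi\in\Ran\one_I(H(K))$ we have $\sum_R\|\one_{\R\setminus I'}(H^\ex(K))S_R\psi\|^2\le C\|\psi\|^2$.
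\end{corollary}

\begin{proof}
We omit $K$ and set
\[
Y_R:=\one_{\R\setminus I'}(H^\ex)S_R\one_I(H),\qquad \Theta:=(H^\ex-E_0)^{-1}\one_{\R\setminus I'}(H^\ex).
\]
The definition of $T_R$ gives
\[
Y_R=\Theta\,Y_R\,(H-E_0)\one_I(H)-\Theta\,T_R\one_I(H).
\]
Here $\|\Theta\|\,\|(H-E_0)\one_I(H)\|\le\frac12$. By Condition~\ref{C2}, the operators $(N^\ex)^{1/2}\Theta$ and $N^{1/2}\one_I(H)$ are bounded. Hence Proposition~\ref{split} shows that the norm $c_L<\infty$ of the column operator $(Y_R)_{R\le L}$ satisfies $c_L\le\frac12c_L+C$, with $C$ independent of $L$.
\end{proof}

\begin{lemma}\label{scales}
Let $\psi_n\in\Ran\one_I(H(K))$ be unit vectors which tend weakly to zero. Then there are $R_n\to\infty$ such that
\[
\liminf_{n\to\infty}\sum_{i=1}^d\|S^i_{R_n}\psi_n\|^2\ge1,\qquad \lim_{n\to\infty}\sum_{i=1}^d\|\one_{\R\setminus I'}(H^\ex(K))S^i_{R_n}\psi_n\|^2=0 .
\]
\end{lemma}

\begin{proof}
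A configuration with at most $\nu$ sites and no gap exceeding $R$ in any direction has diameter at most $\nu R$. Since $\|N^{1/2}\psi_n\|$ is bounded,
\[
1-\sum_i\|S_R^i\psi_n\|^2\le C/\nu+\|\one(D\le\nu R)\psi_n\|^2 .
\]
The projection on the right has finite rank in $\mfh$. Hence $\liminf_n\sum_i\|S^i_R\psi_n\|^2\ge1$ for each fixed $R$. This remains true for $R=2L_n$ if $L_n\to\infty$ slowly enough. As $\|S_R^i\psi_n\|$ is non-increasing in $R$, it holds for any choice of $R_n\in(L_n,2L_n]$. By Corollary~\ref{sylvester} we can choose $R_n$ in this range so that the second sum in the statement is at most $C/L_n$.
\end{proof}

\section{Structure of the isolated spectrum}\label{isolated}

Let $\mcD:=\{A\Omega:A\in\mfa_\infty,\ \omega(A)=0\}$. This space is invariant under $\varphi(P)$ and $g(H)$ for $\varphi\in C^\infty(\T^d)$ and $g\in C_0^\infty(\R)$. For $\xi=A\Omega\in\mcD$, the component of $\xi$ on configurations not contained in $\Lambda_r$ has norm at most $\dist(\alpha^{-1}(A),\mfa(\Lambda_r))$. Therefore the fibers
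\[
\xi(k)=\sum_y\e^{-\ii k\cdot y}\xi(\,\cdot+y)\in\mfh
\]
are smooth in $k$, depend continuously on $A\in\mfa_\infty$, and satisfy
\begin{equation}\label{Dmoments}
\sup_k\|D^n\xi(k)\|<\infty\qquad\text{for all }n .
\end{equation}
Every basis vector of $\mfh$ is such a fiber. By continuity, the vectors $\xi(k)$ obtained from \emph{local} operators $A$ are dense in $\mfh$, for each $k$.

The following proposition contains Theorem~\ref{particles}.

\begin{proposition}\label{frames}
Let $(k_0,E_0)\in\Sigma_1$. Then $E_0$ is an isolated eigenvalue of $H(k_0)$ of finite multiplicity $n$. For every sufficiently small interval $I$ as in \eqref{intervals} there is a neighbourhood $\mcU$ of $k_0$ with the following property. For $k\in\mcU$ the range of $\one_I(H(k))$ has an orthonormal basis $u_1(k),\dots,u_n(k)$ such that:
\begin{enumerate}
\item[(a)] for $\varphi\in C_0^\infty(\mcU)$, the vector with fibers $\varphi(k)u_j(k)$ belongs to $\mcD$;
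\item[(b)] the matrix $\lan u_j(k),H(k)u_l(k)\ran$ is real analytic in $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{M}, $\{k_0\}\times\sigma(H^\ex(k_0))\subset\Sigma_2$. Thus $I'$ does not meet $\sigma(H^\ex(k_0))$ for small $\delta$. The two conclusions of Lemma~\ref{scales} then contradict each other. So $\Ran\one_I(H(k_0))$ contains no infinite orthonormal sequence, which proves the first claim.

Let $I\subset(0,\infty)$ meet $\sigma(H(k_0))$ only in $E_0$. By Lemma~\ref{smooth}, for $k$ in a small neighbourhood $\mcU$ of $k_0$ the spectrum of $H(k)$ keeps a fixed distance from $\partial I$. The projection $\Pi(k):=\one_I(H(k))$ then has rank $n$ and equals $g(H(k))$ for a fixed $g\in C_0^\infty(\R)$. Choose local operators $A_1,\dots,A_n$ with $\omega(A_j)=0$ such that the vectors $\Pi(k_0)\xi_j(k_0)$ are independent, where $\xi_j:=A_j\Omega$. By Lemma~\ref{analytic}, the matrices
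\[
\Gamma_0(k):=\bigl(\lan\xi_j(k),\Pi(k)\xi_l(k)\ran\bigr),\qquad \Gamma_1(k):=\bigl(\lan\xi_j(k),H(k)\Pi(k)\xi_l(k)\ran\bigr)
\]
are real analytic on $\mcU$. After shrinking $\mcU$, the matrix $\Gamma_0$ is invertible. We set $u_l:=\sum_j\Pi\xi_j\,(\Gamma_0^{-1/2})_{jl}$. Then (a) holds because $g(H)\xi_j\in\mcD$, and the matrix in (b) is $\Gamma_0^{-1/2}\Gamma_1\Gamma_0^{-1/2}$.
\end{proof}

\begin{corollary}\label{moments}
Let $\Delta\subset\mcR(K)$ be compact. Then $(D^\ex)^n\one_\Delta(H^\ex(K))$ is bounded for every $n$, and $\lan x\ran^{-1}\one_\Delta(H^\ex(K))$ is compact.
\end{corollary}

\begin{proof}
Let $F$ be the set of $p\in\Sigma$ such that $p+p'\in\{K\}\times\Delta$ for some $p'\in\Sigma$. It is compact, and contained in $\Sigma_1$ by \eqref{kinematics}. Cover $F$ by finitely many of the neighbourhoods from Proposition~\ref{frames}. Then part (a) and \eqref{Dmoments} give $\sup_k\|D^n\one_F(k,H(k))\|<\infty$. The first claim follows, since
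\[
\one_\Delta(M(k))\le\one_F(k,H(k))\otimes\one_F(K-k,H(K-k)).
\]
The second follows from the first, because $\lan x\ran^{-1}(D^\ex)^{-1}$ is compact in each fiber.
\end{proof}

\section{Propagation estimates}\label{propagation}

In this section and the next we fix $K$, and write $H$ and $H^\ex$ for $H(K)$ and $H^\ex(K)$ unless stated otherwise.

Given $E_{\max}\in\mathbb N$, let $\chi$ be smooth and non-decreasing, with $\chi(E)=E$ for $E\le E_{\max}+1$ and $\chi$ constant near $+\infty$. The bounded operator $G:=\chi(H^\ex)$ is multiplication by $G(k):=\chi(M(k))$. By Lemma~\ref{smooth}, $(N^\ex)^{-1/2}M(k)(N^\ex)^{-1/2}$ is smooth in norm and bounded below by $c$. Hence $M(k)^{-1}$ is smooth in norm, and so is $G(k)$, which is a smooth function of it.

For a smooth real vector field $v$ on $\T^d$, the operator
\[
a:=\tfrac12\bigl(v(k)\cdot x+x\cdot v(k)\bigr)
\]
is the self-adjoint generator of the flow of $v$. We have $\ii[G,a]=v\cdot\nabla G$. All iterated commutators of $a$ with smooth functions of $G$ are bounded.

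\begin{proposition}\label{mourre}
For all but countably many $E_0\in\mcR(K)\cap(-\infty,E_{\max})$ there are a vector field $v$ and an open interval $I_0\ni E_0$, with compact closure in this set, such that
\begin{equation}\label{mourre-est}
\one_{I_0}(G)\,\ii[G,a]\,\one_{I_0}(G)\ge\one_{I_0}(G).
\end{equation}
\end{proposition}

\begin{proof}
We first reduce to matrices near an arbitrary point $(k_0,E_0)$, with $E_0$ in the above set. The pairs $(E',E'')\in\sigma(H(k_0))\times\sigma(H(K-k_0))$ with $E'+E''=E_0$ form a compact set. By \eqref{kinematics} and Proposition~\ref{frames} this set is discrete, hence finite. For each such pair take the tensor products of the two bases from Proposition~\ref{frames}. Together they give a smooth family of isometries $u(k)\colon\C^n\to\mfh\otimes\mfh$, possibly with $n=0$, such that near $k_0$
\[
M(k)u(k)=G(k)u(k)=u(k)\mu(k).
\]
Here $\mu$ is a real analytic Hermitian matrix with $\mu(k_0)=E_0$. As $\Sigma$ is closed, there is $\delta>0$ such that, for $k$ near $k_0$, the range of $u(k)$ contains the spectral subspace of $M(k)$ for $(E_0-\delta,E_0+\delta)$. Differentiating $Gu=u\mu$ we obtain
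\begin{equation}\label{FH}
\lan uw',(\nabla G)uw\ran=\lan w',(\nabla\mu)w\ran
\end{equation}
whenever $w,w'$ are eigenvectors of $\mu(k)$ with the same eigenvalue.

Call $(k,E)$ \emph{stationary} if some density matrix $\rho$ on $\ker(M(k)-E)$ satisfies $\tr(\rho\nabla G(k))=0$. Suppose that such a point is close to $(k_0,E_0)$. By \eqref{FH} there is then a non-zero $n\times n$ matrix $w$ with $\mu(k)w=Ew$ and $\tr(w^*\nabla\mu(k)w)=0$. This means that $E$ is a critical value of the real analytic function
\[
(k,w)\mapsto \tr(w^*\mu(k)w)/\tr(w^*w).
\]
A real analytic function on an open set has at most countably many critical values \cite{SS}. Covering by countably many neighbourhoods, we see that stationary points have only countably many energies.

Let $E_0$ not be one of them. For each $k_0$, the set of vectors $\tr(\rho\nabla G(k_0))$, with $\rho$ a density matrix on $\Ran u(k_0)$, is compact and convex and does not contain zero. Hence there is $e\in\R^d$ with $u^*(e\cdot\nabla G)u\ge2$ at $k_0$. By continuity $u^*(e\cdot\nabla G)u\ge1$ near $k_0$. We cover $\T^d$ by finitely many such neighbourhoods and glue the vectors $e$ with a partition of unity. The resulting field $v$ satisfies \eqref{mourre-est} for small $I_0$.
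\end{proof}

We call the intervals $I_0$ obtained in this way, for any $E_{\max}$, \emph{Mourre intervals}. Let $\mcO(K)$ be their union. Then $\mcT(K):=\mcR(K)\setminus\mcO(K)$ is countable and relatively closed.

\begin{proposition}\label{escape}
Let $I_0$ be a Mourre interval, $g\in C_0^\infty(I_0)$ and $b\in\R$. Then
\begin{equation}\label{prop-est}
\bigl\|\lan x\ran^{-4}\e^{-\ii tH^\ex}g(H^\ex)\one(\pm a\ge b)\bigr\|\le C\lan t\ran^{-4},\qquad \pm t\ge0 .
\end{equation}
The spectrum of $H^\ex$ in $\mcO(K)$ is absolutely continuous.
\end{proposition}

\begin{proof}
We use \cite[Theorem 1.1]{HSS}. It states that if \eqref{mourre-est} holds and all iterated commutators of $a$ with $f(G)$, $f\in C_0^\infty(\R)$, are bounded, then
\[
\|\one(a\le b+t/2)\,\e^{-\ii tG}g(G)\one(a\ge b)\|=O(t^{-\infty}),\qquad t\to\infty .
\]
We have $\e^{-\ii tG}g(G)=\e^{-\ii tH^\ex}g(H^\ex)$. Moreover $\lan x\ran^{-4}(1+a^2)^2$ is bounded, as $a$ is a first order differential operator in $k$ with smooth coefficients. This proves \eqref{prop-est} for the upper sign. For the lower sign we apply the theorem to $(-G,-a)$.

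By \eqref{prop-est}, the function $t\mapsto\lan\phi',\e^{-\ii tH^\ex}g(H^\ex)\phi\ran$ is integrable for dense sets of $\phi$ and $\phi'$. This gives absolute continuity.
\end{proof}

\section{Wave operators and asymptotic completeness}\label{AC}

We first show that the interaction between two particles has short range.

\begin{lemma}\label{short}
Let $\Delta\subset\mcR(K)$ be compact and $\phi\in\Ran\one_\Delta(H^\ex)$. Then $J\phi$ is in the domain of $H$, and $V:=HJ-JH^\ex$ satisfies
\[
\|V\phi\|\le C_\Delta\|\lan x\ran^{-4}\phi\|^{1/2}\|\phi\|^{1/2}.
\]
\end{lemma}

\begin{proof}
We begin on the full spaces. As a form, $V=\sum_BV_B$, where $V_B:=h_BJ-Jh_B^\ex$. We have $\|V_B\|\le3\|h_B\|$ and $V_B=Q_BV_BQ_B^\ex$.

Suppose that $|x|>2D^\ex+4r$ for the pair $(X,Y)$. Then $\dist(X,Y)>D^\ex+4r$, so $B$ meets at most one of $X$ and $Y$. A change of that configuration inside $B$ increases its diameter, and decreases the distance, by at most $2r$. The pair thus stays separated, and $V_B|X,Y\ran=0$.

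Let $\one_r:=\one(|x|\le2D^\ex+4r)$ and suppose that $N^\ex\phi=\nu\phi$. The vectors $V_B\phi$ are supported on configurations with at most $\nu+|B|$ sites. The Cauchy--Schwarz inequality and $\sum_yQ_{\Lambda_r(y)}\le|\Lambda_r|N$ therefore give
\[
\Bigl\|\sum_yV_{\Lambda_r(y)}\phi\Bigr\|\le3\|h_{\Lambda_r}\|\,|\Lambda_r|\,\nu^{1/2}(\nu+|\Lambda_r|)^{1/2}\,\|\one_r\phi\| .
\]
For general $\phi$ we sum over $\nu$, which replaces the right hand side by $O(r^{-\infty})\|(N^\ex)^2\one_r\phi\|$. We have $N^\ex\le2(D^\ex)^d$ and $\one_r\le C(1+r)^2\lan x\ran^{-2}(D^\ex)^2$. Summing over $r$, we get
\[
|\lan\psi,V\phi\ran|\le C\|\psi\|\,\|\lan x\ran^{-2}(D^\ex)^{2d+2}\phi\|\le C\|\psi\|\,\|\lan x\ran^{-4}\phi\|^{1/2}\|(D^\ex)^{4d+4}\phi\|^{1/2}.
\]
This holds in every fiber by Remark~\ref{fibers}. Corollary~\ref{moments} completes the proof.
\end{proof}

Given a Mourre interval and its conjugate operator $a$, we set $P_+:=\one(a\ge0)$ and $P_-:=1-P_+$.

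\begin{proposition}\label{existence}
The limits
\[
W^\pm(K):=\operatorname*{s-lim}_{t\to\pm\infty}\e^{\ii tH}J\e^{-\ii tH^\ex}\one_{\mcO(K)}(H^\ex)
\]
exist, intertwine $H^\ex$ with $H$, and satisfy $W^\pm(K)^*W^\pm(K)=P_{\rm s}\one_{\mcO(K)}(H^\ex)$. If $I_0$ is a Mourre interval and $g\in C_0^\infty(I_0)$, then $(W^\pm(K)-J)g(H^\ex)P_\pm$ is compact.
\end{proposition}

\begin{proof}
Lemma~\ref{short} and Proposition~\ref{escape} give
\[
\|V\e^{-\ii tH^\ex}g(H^\ex)\one(\pm a\ge b)\|\le C\lan t\ran^{-2},\qquad\pm t\ge0.
\]
By Cook's method the limits exist on a total set, hence everywhere, and the intertwining property follows. Moreover,
\[
(W^\pm(K)-J)g(H^\ex)P_\pm=\ii\int_0^{\pm\infty}dt\,\e^{\ii tH}Vg(H^\ex)\e^{-\ii tH^\ex}P_\pm
\]
converges in norm. The operator $Vg(H^\ex)$ is compact by Lemma~\ref{short} and Corollary~\ref{moments}, so the integral is compact.

Pairs which are not separated satisfy $|x|\le2D^\ex$. Hence $(1-\one_{\rm sep})(D^\ex)^{-1}$ is compact, and so is $(1-\one_{\rm sep})g(H^\ex)$. By absolute continuity, $\e^{-\ii tH^\ex}\one_{\mcO(K)}(H^\ex)$ tends weakly to zero. The formula for $W^\pm(K)^*W^\pm(K)$ now follows from \eqref{JJ}.
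\end{proof}

\begin{proposition}\label{enss}
Let $I,I'$ be as in \eqref{intervals}, with $I'$ contained in a Mourre interval $I_0$. Let $g\in C_0^\infty(I_0)$ be real and equal to one on $I'$. If $\psi_n\in\Ran\one_I(H)$ are unit vectors which tend weakly to zero, then
\[
\liminf_{n\to\infty}\sum_\pm\|P_\pm g(H^\ex)W^\pm(K)^*\psi_n\|>0 .
\]
\end{proposition}

\begin{proof}
Choose $R_n$ as in Lemma~\ref{scales}, and set
\[
\phi_n^i:=S^i_{R_n}\psi_n,\qquad \phi_n:=\one_{I'}(H^\ex)\sum_i\phi^i_n .
\]
Then $\phi_n^i-\one_{I'}(H^\ex)\phi_n^i\to0$. By Corollary~\ref{moments} this implies $\one(D^\ex>R_n)\phi_n^i\to0$.

The pairs in the support of $\phi_n^i$ satisfy $\dist(X,Y)>R_n$ and $|x|>R_n$. In particular $\phi_n$ tends weakly to zero. Those among these pairs with $D^\ex\le R_n$ are separated, and on them $J=2^{-1/2}(S_{R_n}^i)^*$. Consequently
\begin{equation}\label{overlap}
\lan\psi_n,J\phi_n\ran=2^{-1/2}\sum_i\|\phi^i_n\|^2+o(1),
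\end{equation}
which stays away from zero by Lemma~\ref{scales}. On the other hand $\phi_n=g(H^\ex)(P_++P_-)\phi_n$. The compactness in Proposition~\ref{existence} therefore gives
\[
\lan\psi_n,J\phi_n\ran=\sum_\pm\lan P_\pm g(H^\ex)W^\pm(K)^*\psi_n,\phi_n\ran+o(1).
\]
Since $\|\phi_n\|\le d$, comparison with \eqref{overlap} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{escape} and~\ref{existence}, $\Ran W^+(K)$ is closed, reduces $H$, and lies in the absolutely continuous subspace of $H$ for $\mcR(K)$. We claim that it is the whole continuous subspace for $\mcR(K)$.

Suppose not. Since $\mcT(K)$ is countable, there is then a unit vector $\psi\perp\Ran W^+(K)$ in the continuous subspace, with $\psi\in\Ran\one_I(H)$ for some $I$ as in Proposition~\ref{enss}. By Wiener's theorem there are $t_n\to\infty$ such that $\psi_n:=\e^{-\ii t_nH}\psi$ tends weakly to zero. We have $W^+(K)^*\psi_n=0$ and
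\[
P_-g(H^\ex)W^-(K)^*\psi_n=P_-g(H^\ex)\e^{-\ii t_nH^\ex}W^-(K)^*\psi .
\]
This tends to zero, because the adjoint of \eqref{prop-est} shows that $P_-g(H^\ex)\e^{-\ii tH^\ex}\to0$ strongly as $t\to\infty$. We have reached a contradiction with Proposition~\ref{enss}. The same argument, with $t_n\to-\infty$, applies to $W^-(K)$.

In particular $H(K)$ has no singular continuous spectrum in $\mcR(K)$. Eigenvectors are orthogonal to both ranges. By Proposition~\ref{enss} there is thus no infinite orthonormal sequence of eigenvectors with eigenvalues in $I$. This proves (c).

The continuous subspace of $H^\ex(K)$ for $\mcR(K)$ is the range of $\one_{\mcO(K)}(H^\ex(K))$. So the fiber of $\hil_2$ is the initial space of $W^\pm(K)$. Parts (a) and (b) follow by taking direct integrals over $K$ and using dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{HR}]
We work on the full spaces. Approximate $\alpha^{-1}(A)$ and $\alpha^{-1}(A')$ by operators with zero expectation in the product state, localized in the cube of radius $|y-z|/5$. The translates of these operators by $y$ and $z$ create separated pairs. Hence
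\[
\tau_y(A)\tau_z(A')\Omega=\sqrt2\,J\bigl(U(y)A\Omega\otimes U(z)A'\Omega\bigr)+O(\lan y-z\ran^{-\infty}).
\]
The $\ell^1$-norms of $f_t$ and $f_t'$ are polynomially bounded. The velocity supports are disjoint, so by non-stationary phase the sum of $|f_t(y)f'_t(z)|$ over $|y-z|\le\epsilon|t|$ is $O(|t|^{-\infty})$ for some $\epsilon>0$. Therefore
\[
A_tA_t'\Omega=\sqrt2\,\e^{\ii tH}J\e^{-\ii tH^\ex}P_{\rm s}(\xi\otimes\xi')+O(|t|^{-\infty}).
\]
The function $k\mapsto\varepsilon(k)+\varepsilon'(K-k)$ has no critical points on the support of $f(k)f'(K-k)$. Thus $P_{\rm s}(\xi\otimes\xi')\in\hil_2$, and the first claim follows.

It remains to show that these vectors are total in $\hil_2$. Outside a closed null set, the eigenvalues of a real analytic Hermitian matrix have locally constant multiplicities. There the eigenvalues and eigenprojections are analytic. By Proposition~\ref{frames}, $\hil_1$ is therefore spanned by subspaces $\{\varphi(k)u(k):\varphi\in L^2(\mcU)\}$. Here $\mcU$ is a ball, $u(k)$ is a normalized eigenvector with analytic eigenvalue $\varepsilon(k)$, and $\varphi u\in\mcD$ for $\varphi\in C_0^\infty(\mcU)$.

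Consider the tensor product of two such subspaces. If $\nabla\varepsilon(k)-\nabla\varepsilon'(k')$ vanishes identically, then its fibers lie in the pure point subspaces of $H^\ex(K)$, so it is orthogonal to $\hil_2$. Otherwise this difference vanishes only on a closed null set. The set of $(k,k')$ where it does not vanish and the total energy-momentum lies in $\mcR$ is open. Cover this set by products of small balls. Smooth functions $\varphi,\varphi'$ supported in these balls give vectors $\xi\otimes\xi'$ as in the statement. They are total in the part of the tensor product which lies over $\mcR$.
\end{proof}

\section{The transverse field Ising model}\label{ising}

In this section we prove Theorem~\ref{ising-thm}. Constants do not depend on $\Lambda$, and all cubes are intersected with $\Lambda$. In the basis $\sigma\in\{\pm1\}^\Lambda$ which diagonalizes $\sigma^{(3)}$, the Hamiltonian $H_\Lambda$ has a unique normalized ground state $\Psi>0$, with energy $E_\Lambda$. Let $\pi:=\Psi^2$. Every vector has the form $f\Psi$ with $f\in L^2(\pi)$, and $\|f\|$ denotes the norm in $L^2(\pi)$.

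By the Trotter formula, $\pi$ and the imaginary time correlations are limits of marginals and correlations of finite ferromagnetic Ising models. Hence the classical correlation inequalities apply. By \cite[Theorem 1.1]{BG}, the two-point function of the space-time Ising model decays exponentially for $\lambda<\lambda_c$. With the Griffiths inequality this gives $\gamma_0>0$ such that
\begin{equation}\label{decay}
0\le\lan\sigma_y\Psi,\e^{-t(H_\Lambda-E_\Lambda)}\sigma_z\Psi\ran\le C\e^{-\gamma_0(|y-z|+t)},\qquad t\geq 0,
\end{equation}
uniformly for all couplings in $[0,\lambda]$.

\subsection{Verification of Condition~\ref{C1}}

We use the domination argument of \cite{Si}. For real $f$ with mean zero, choose $C_f$ so that the functions $C_f\sum_y\sigma_y\pm f$ are increasing. The FKG inequality gives
\[
\lan f\Psi,\e^{-t(H_\Lambda-E_\Lambda)}f\Psi\ran\le C_f^2\sum_{y,z\in\Lambda}\lan\sigma_y\Psi,\e^{-t(H_\Lambda-E_\Lambda)}\sigma_z\Psi\ran .
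\]
Letting $t\to\infty$ in \eqref{decay}, we see that $H_\Lambda$ has a gap of at least $\gamma_0$ for all couplings in $[0,\lambda]$. At zero coupling the ground state is a product state.

We now apply the spectral flow theorem \cite[Sections 4 and 5]{BMNS}, see also \cite{NSY}. For a smooth path of finite range, translation invariant interactions with a uniform gap in finite volume, it provides automorphisms $\alpha_\Lambda$ with the following properties:
\begin{itemize}
\item The final ground state composed with $\alpha_\Lambda$ is the initial one.
\item The maps $\alpha_\Lambda^{\pm1}$ obey Lieb--Robinson bounds with faster than polynomial decay, uniformly in $\Lambda$.
\item They converge strongly to automorphisms $\alpha^{\pm1}$ which commute with translations.
\end{itemize}
Thus the ground states converge to a state $\omega$ which satisfies Condition~\ref{C1}. The projections $p_y:=\alpha_\Lambda(n_y)$ satisfy
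\begin{equation}\label{py}
p_y\Psi=0,\qquad\dist\bigl(p_y,\mfa(\Lambda_r(y))\bigr)=O(r^{-\infty}).
\end{equation}

\subsection{Verification of Condition~\ref{C2}}

We need two properties of $\pi$. Let $\sigma^z$ be $\sigma$ with the spin at $z$ flipped. By the Trotter formula, removing the bonds at $z$ changes each matrix element of $\e^{-H_\Lambda}$ by a factor of at most $\e^{2d\lambda}$. After the removal the spin at $z$ evolves by $\exp(\sigma^{(1)}_z)$. As $\Psi$ is proportional to $\e^{-H_\Lambda}\Psi$, we obtain $\Psi(\sigma^z)\le\e^{4d\lambda}\coth(1)\Psi(\sigma)$. Hence there is $\theta>0$ such that all conditional probabilities of a single spin lie in $[\theta,1-\theta]$.

Next, \cite[Theorem 1.1]{DSS} states that in a finite ferromagnetic Ising model
\[
\lan\sigma_z\ran_{g+b}-\lan\sigma_z\ran_{g-b}\le\lan\sigma_z\ran_b-\lan\sigma_z\ran_{-b}
\]
for all external fields $g$ and $b\ge0$. The fields may be infinite, though not both at the same site. Let $\pi'$ be $\pi$ conditioned on the values of any set of spins other than $\sigma_y,\sigma_z$. We let $g$ impose these values, and take $b=\infty$ at $y$ and zero elsewhere. With the FKG inequality and \eqref{decay} this gives
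\begin{equation}\label{influence}
0\le\pi'(\sigma_z=1\,|\,\sigma_y=1)-\pi'(\sigma_z=1\,|\,\sigma_y=-1)\le C\e^{-\gamma_0|y-z|}.
\end{equation}

Let $\mathbb E_{y,r}$ be the conditional expectation given the spins outside $\Lambda_r(y)$.

\begin{lemma}\label{poincare}
There is $\ell<\infty$ such that $\|f-\mathbb E_{y,r}f\|^2\le C(1+r)^\ell\sum_{z\in\Lambda_r(y)}\|f-\mathbb E_{z,0}f\|^2$.
\end{lemma}

\begin{proof}
The influence matrix of a measure on $\{\pm1\}^n$ has the differences in \eqref{influence} as its off-diagonal entries, and zero diagonal. Suppose that its largest eigenvalue is at most $\eta_j$ under every conditioning which leaves $j+1$ spins free. Then, by \cite{ALO}, the Glauber dynamics has spectral gap at least $n^{-1}\prod_{j=1}^{n-1}(1-\eta_j/j)$. Equivalently, the variance of $f$ is at most $\prod_j(1-\eta_j/j)^{-1}$ times the sum of its mean single-site variances.

We apply this to $\pi$ conditioned on the spins outside $\Lambda_r(y)$. Bounding the eigenvalue by the row sums, we can take $\eta_j=\min(C,(1-2\theta)j)$. The product is then polynomially bounded in $n$. It remains to average over the outside spins.
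\end{proof}

\begin{lemma}\label{outside}
If $f$ depends only on the spins outside $\Lambda_r(y)$, then $\|p_yf\Psi\|\le O(r^{-\infty})\|f\|$.
\end{lemma}

\begin{proof}
Two conditional measures whose conditions differ at a single site $z'$ are stochastically ordered. By a monotone coupling and \eqref{influence}, their marginals on a set $F$ of free sites differ by at most $C\sum_{z\in F}\e^{-\gamma_0|z-z'|}$ in total variation. Changing one spin at a time, we obtain two statements, with errors exponentially small in $r$.

First, let $\zeta$ denote the spins outside $\Lambda_{r/3}(y)$, and let $\Phi_\zeta:=\pi(\,\cdot\,|\zeta)^{1/2}$, a unit vector for the spins inside this cube. Up to a small error in norm, $\Phi_\zeta$ depends only on the spins in $\Lambda_{2r/3}(y)$. Here we use that $\|\sqrt{\pi_1}-\sqrt{\pi_2}\|_2^2\le\|\pi_1-\pi_2\|_1$. Second, let $\eta$ denote the spins outside $\Lambda_r(y)$. Up to a small error in total variation, the law of the spins in $\Lambda_{2r/3}(y)$ given $\eta$ does not depend on $\eta$.

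The reduced density matrix of the vector $\pi(\,\cdot\,|\eta)^{1/2}$ on $\Lambda_{r/3}(y)$ is
\[
\rho_\eta=\sum_\zeta\pi(\zeta|\eta)\,|\Phi_\zeta\ran\lan\Phi_\zeta| .
\]
By the two statements, $\rho_\eta$ is exponentially close in trace norm to its average over $\eta$. This average is the reduced density matrix of $\Psi$.

By \eqref{py} there is $p'\in\mfa(\Lambda_{r/3}(y))$ such that $\|p_y-p'\|$, and hence $\|p'\Psi\|$, is $O(r^{-\infty})$. Then
\[
\|p'f\Psi\|^2=\sum_\eta\pi(\eta)|f(\eta)|^2\tr(\rho_\eta\,p'^*p')\le O(r^{-\infty})\|f\|^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ising-thm}]
Set $\mathbb E_{y,-1}:=1$. Up to its mean, which does not contribute to $p_yf\Psi$, the function $f$ is the finite sum $\sum_{r\ge0}(\mathbb E_{y,r-1}-\mathbb E_{y,r})f$. The $r$-th term depends only on the spins outside $\Lambda_{r-1}(y)$ and has norm at most $\|f-\mathbb E_{y,r}f\|$. By Lemmas~\ref{outside} and~\ref{poincare} and the Cauchy--Schwarz inequality,
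\[
\|p_yf\Psi\|^2\le\sum_{r\ge0}c_r\sum_{z\in\Lambda_r(y)}\|f-\mathbb E_{z,0}f\|^2,\qquad c_r=O(r^{-\infty}).
\]
With the inner sums running over unordered pairs $\{\sigma,\sigma^z\}$, we have
\begin{align*}
\sum_z\|f-\mathbb E_{z,0}f\|^2&=\sum_z\sum_{\{\sigma,\sigma^z\}}\frac{\pi(\sigma)\pi(\sigma^z)}{\pi(\sigma)+\pi(\sigma^z)}\,|f(\sigma)-f(\sigma^z)|^2\\
&\le\frac12\sum_z\sum_{\{\sigma,\sigma^z\}}\Psi(\sigma)\Psi(\sigma^z)\,|f(\sigma)-f(\sigma^z)|^2=\frac12\lan f\Psi,(H_\Lambda-E_\Lambda)f\Psi\ran .
\end{align*}
Therefore $\sum_yp_y\le C(H_\Lambda-E_\Lambda)$. We evaluate this in $A\Psi$ for a local $A$, keep finitely many terms on the left, and let $\Lambda\uparrow\Z^d$. This gives $\|N^{1/2}A\Omega\|^2\le C\lan A\Omega,HA\Omega\ran$. Such vectors form a core for $H$, so Condition~\ref{C2} holds.
\end{proof}

\appendix

\section{Local form of the Hamiltonian}\label{local-form}

\begin{proof}[Proof of Lemma~\ref{local}]
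As in \cite[Appendix D]{Ki}, we first replace $h$ by a density which annihilates $\Omega$. Let $w$ be a real Schwartz function with integral one whose Fourier transform is supported in $(-c,c)$. Put
\[
h':=\int dt\,w(t)\beta_t(h)-\omega(h).
\]
Then $h'\in\mfa_\infty$ is self-adjoint, and $h'\Omega=0$ because of the gap. The generator of the dynamics commutes with $\beta_t$. Hence, for $A\in\mfa_\infty$, the sum $\sum_y[\tau_y\beta_t(h),A]$ does not depend on $t$. It converges absolutely, with a bound polynomial in $t$. Thus \eqref{generator} holds with $h'$ in place of $h$.

Let $b_r\in\mfa(\Lambda_r)$ be the partial expectation of $\alpha^{-1}(h')$ in the product state outside $\Lambda_r$, and let $b_{-1}:=0$. Then $b_r$ is self-adjoint, annihilates $\bigotimes_{\Lambda_r}e_0$, and differs from $\alpha^{-1}(h')$ by $O(r^{-\infty})$. The operators
\[
h_{\Lambda_r(y)}:=\alpha\tau_y(b_r-b_{r-1})
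\]
have the stated properties, and $H|Z\ran=\sum_Bh_B|Z\ran$. The vectors $|Z\ran$ span a core for $H$, on which $H\le CN$ by \eqref{QN}. Together with Condition~\ref{C2} this shows that the form domains coincide. The identity extends to the form domain by \eqref{QN}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{smooth}]
Write $\hil'=\ell^2(\Z^d)\otimes\mfh$, where the first factor records $m(Z)$. Let $H_j$ be the block of the form $H$ from $m=0$ to $m=j$, so that $H(k)=\sum_j\e^{-\ii k\cdot j}H_j$. If $\lan Z'|h_B|Z\ran\ne0$, then $Z$ and $Z'$ both meet $B$ and agree outside it. Hence $|m(Z)-m(Z')|\le2r$. The Cauchy--Schwarz inequality gives
\[
\|N^{-1/2}H_jN^{-1/2}\|\le\sum_{2r\ge|j|}|\Lambda_r|\,\|h_{\Lambda_r}\|=O(|j|^{-\infty}).
\]
This proves boundedness and smoothness. The lower bound holds for almost every $k$ by Condition~\ref{C2}, and for every $k$ by continuity.
\end{proof}

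\section{Analyticity of the mass shells}

The automorphism $\alpha$ need not preserve exponential localization. We therefore derive analyticity from the Lieb--Robinson bound for the original local operators.

\begin{lemma}\label{analytic}
Let $I\subset(0,\infty)$ be a compact interval. Let $\mcU\subset\T^d$ be an open set on which $\sigma(H(k))$ keeps a fixed positive distance from $\partial I$. Let $A,A'$ be local operators with $\omega(A)=\omega(A')=0$, and put $\xi:=A\Omega$, $\xi':=A'\Omega$. If $w(E)=\one_I(E)$ or $w(E)=E\one_I(E)$, then
\[
F(k):=\lan\xi(k),w(H(k))\xi'(k)\ran
\]
is real analytic on $\mcU$.
\end{lemma}

\begin{proof}
For $s\in\mathbb N$ let $w_s$ be the convolution of $w$ with the Gaussian of variance $1/s$. Thus $w_s(E)=\int dt\,\hat w(t)\e^{-t^2/(2s)}\e^{\ii tE}$ with a bounded function $\hat w$. Gaussian convolution preserves affine functions. Hence $w_s-w$ is exponentially small in $s$, uniformly outside any neighbourhood of $\partial I$. Define
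\[
F_s(k):=\sum_y\e^{-\ii k\cdot y}\int dt\,\hat w(t)\e^{-t^2/(2s)}\,\omega\bigl([\tau_y(A^*),\beta_t(A')]\bigr).
\]
By \eqref{LR}, $F_s$ is analytic and bounded by $C\e^{c_1s}$ on a complex neighbourhood of $\T^d$ which does not depend on $s$.

For real $k$, the first term of the commutator contributes $\lan\xi(k),w_s(H(k))\xi'(k)\ran$. The second term is a matrix element of $w_s(-H(-k))$ between fibers of $A'^*\Omega$ and $A^*\Omega$. It is exponentially small since $I\subset(0,\infty)$. Thus $|F_s-F|\le C\e^{-c_2s}$ on $\mcU$, with $c_2>0$.

Let $k$ lie in a compact subset of $\mcU$ and let $e\in\R^d$ be a unit vector. The function $\zeta\mapsto(F_{s+1}-F_s)(k+\zeta e)$ is analytic on a fixed disc around zero. It is bounded by $C\e^{c_1s}$ on the disc and by $C\e^{-c_2s}$ on its real diameter. The two-constants theorem for the half-disc gives
\[
|(F_{s+1}-F_s)(k+\ii\eta e)|\le C\exp\bigl(-c_2s+C(c_1+c_2)|\eta|s\bigr).
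\]
For small $|\eta|$ this is summable in $s$. Hence $F_s$ converges uniformly on a complex neighbourhood of each point of $\mcU$, and the limit is an analytic extension of $F$.
\end{proof}

\end{document}
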